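# Broer's vanishing problem has a negative answer in type $E_8$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $I$ be an ideal of a Borel subalgebra, contained in its nilradical. We ask whether dominant line bundles on $G\times^B I$ have no higher cohomology. For nilradicals of parabolic subalgebras the question goes back to Broer, and in type $A$ it was answered affirmatively by Kato. We show that the answer is negative in type $E_8$, already for the nilradical of a parabolic subalgebra. We also exhibit a generalised Kostka–Foulkes polynomial, with dominant indices, that has a negative coefficient. The examples can be described in terms of a maximal abelian ideal in a Levi subalgebra and the $\mathbb Z$-grading defined by its normaliser. In addition, we disprove the Blasiak–Morse–Pun vanishing conjecture for Schubert varieties, and we prove in all types the untwisted vanishing expected by Fenn and Sommers.

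## 1. Introduction

### The problem

Let $G$ be a simply connected simple complex group. Let $B$ be a Borel subgroup whose roots are the positive ones, and let $\mathfrak n$ be the nilradical of $\mathfrak b$. An *ideal* is a $B$-stable subspace $I\subset\mathfrak n$. We write $|I|$ for the sum of its roots.

For a $B$-module $N$, let $\mathcal L(N)$ be the bundle $G\times^B N^*$ on $G/B$, and put $\mathcal L(\lambda)=\mathcal L(\mathbb C_\lambda)$. Then $H^0(\mathcal L(\lambda))=V_\lambda^*$ for dominant $\lambda$. Set
$$H^i_j(I,\lambda)=H^i\bigl(G/B,\ \mathcal L(S^jI\otimes\mathbb C_\lambda)\bigr).$$
The sum over $j$ is the cohomology of the pullback of $\mathcal L(\lambda)$ to $G\times^BI$.

Let $P\supset B$ be a parabolic subgroup with Levi subgroup $L$ and nilradical $\mathfrak u_P$. Let $\mathcal V_\lambda=G\times^P(V^L_\lambda)^*$, where $V_\lambda^L$ is the simple $L$-module of highest weight $\lambda$. Then
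$$\bigoplus_j H^i_j(\mathfrak u_P,\lambda)=H^i\bigl(T^*(G/P),\mathcal V_\lambda\bigr).$$

**Vanishing problem.** *Is $H^i_j(I,\lambda)=0$ for all $i>0$, all $j\ge0$ and all dominant $\lambda$?*

For $I=\mathfrak u_P$ this goes back to Broer [Br2, 3.16]. In type $A$ it appears as a conjecture in Shimozono–Weyman [SW], and Chen and Haiman extended that conjecture to all ideals. See the introductions of [BMP] and [Ka] for the history.

Vanishing implies that the generalised Kostka–Foulkes polynomials of [P2],
$$m^{\lambda}_{\kappa,I}(q)=\sum_{i,j}(-1)^i\,[H^i_j(I,\lambda):V_\kappa^*]\,q^j,$$
have nonnegative coefficients.

### Previous results

In arbitrary type, Broer proved vanishing for $I=\mathfrak n$ [Br1], and for $I=\mathfrak u_P$ when $\lambda$ is a character of $P$ [Br2]. Hague [Ha] treated further classes of weights in the parabolic case. Panyushev [P2] proved vanishing for every $I$ when $\lambda$ is large enough, for example when $\lambda+\rho-|I|$ is dominant.

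In type $A$, Blasiak, Morse and Pun [BMP] proved positivity, and Kato [Ka] proved vanishing for all $I$ and all dominant $\lambda$; see also Grantcharov [Gr]. Conjecture 3.4(ii) of [BMP] predicts that vanishing persists when $G/B$ is replaced by any Schubert variety $X_w$. Kato proved this for "tame" $w$ and left the general case open.

For $\lambda=0$, Fenn and Sommers [FS, §5.1] proved vanishing in type $A$ and stated that they expect it in all types. It was known for nilradicals of parabolics, for the Jacobson–Morozov ideals $\mathfrak g_{\ge2}$ [Hi, P1], and, by computations of Fenn, for most ideals in exceptional types.

### New results

We use Bourbaki's numbering for $E_8$: the nodes $1,3,4,5,6,7,8$ form a chain, and node $2$ is joined to node $4$.

**Theorem 1.** *Let $G$ be of type $E_8$, and let $P$ be the parabolic subgroup whose Levi subgroup has simple roots $\alpha_1,\alpha_3,\alpha_4,\alpha_5$.*

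*(a) Let $\lambda=a\omega_1+b\omega_3+c\omega_5$ with $a\ge0$, $b\ge1$, $c\ge3$. Then $H^1_j(\mathfrak u_P,\lambda)\neq0$ for $4\le j\le c+1$. In particular, $H^1(T^*(G/P),\mathcal V_\lambda)\ne0$.*

*(b) The rank $10$ bundle $\mathcal V_{\omega_3}$ also has nonzero higher cohomology on $T^*(G/P)$.*

*(c) Let $I'\subset\mathfrak u_P$ be the ideal spanned by the root spaces of $\mathfrak u_P$ whose roots involve $\alpha_5$. The coefficient of $q^4$ in $m^{\omega_3+3\omega_5}_{4\omega_5,\,I'}(q)$ is $-1$.*

So Broer's problem has a negative answer, and neither Kato's vanishing theorem nor the Blasiak–Morse–Pun positivity theorem extends to all types.

**Theorem 2.** *Let $G=GL_{42}$, and let $I$ be spanned by the matrix units $E_{rs}$ with $s-r\ge6$. There is a Schubert variety $X_w\subset G/B$ such that, for all large $j$,*
$$H^1(X_w,\mathcal L(S^jI))\neq0\qquad\text{and}\qquad\chi(X_w,\mathcal L(S^jI))<0.$$
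*Hence [BMP, Conjecture 3.4(ii)] is false. Moreover, a nonsymmetric Catalan function of partition weight can have a negative monomial coefficient.*

**Theorem 3.** *For every simple $G$ and every ideal $I$, we have $H^i_j(I,0)=0$ for all $i>0$ and $j\ge0$.*

We do not decide the vanishing problem for general $\lambda\ne0$ in types other than $A$ and $E_8$. Nor do we decide positivity of $m^\lambda_{\kappa,I}$ when $I=\mathfrak u_P$.

### The idea

We grade $\mathfrak g$ so that the upper half of the *Levi subalgebra* of $P$ is an abelian ideal $\mathfrak a$. Similarly, Panyushev [P3] attaches to an abelian ideal the $\mathbb Z$-grading defined by its normaliser, and shows that a maximal abelian ideal is the upper half of this grading; we use his theorem to state a general criterion (Proposition 5).

On the flag variety of the degree zero subgroup, the bundle defined by $\mathfrak u_P$ then has a direct summand whose Koszul complex is built from $\Lambda^\bullet\mathfrak a$. The single weight $|\mathfrak a|$ can therefore obstruct vanishing. The combination of Koszul complexes with Bott's theorem is the standard technique of Kempf, Lascoux and Weyman [We].

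Theorem 2 also comes from restricting to the degree zero part of a grading. Theorem 3 is proved by a different argument. No computer calculation is used.

## 2. An obstruction from abelian ideals

### Two standard tools

We use Bott's theorem in the following form. If $\mu+\rho$ is orthogonal to a root, then $\mathcal L(\mu)$ has no cohomology. Otherwise $w(\mu+\rho)=\kappa+\rho$ for a unique $w$ with $\kappa$ dominant, and the only cohomology is $V_\kappa^*$, in degree $\ell(w)$. The same holds for a standard Levi subgroup, with its roots and Weyl group and with the same $\rho$. Note that $\mathcal L(N)$ is filtered by the $\mathcal L(\mu)$, where $\mu$ runs over the weights of $N$.

An exact sequence $0\to U\to E\to A\to0$ of modules for a Borel subgroup gives two exact Koszul complexes:
$$0\to\mathcal L(\Lambda^jA)\to\cdots\to\mathcal L(S^{j-1}E\otimes A)\to\mathcal L(S^jE)\to\mathcal L(S^jU)\to0,\tag{1}$$
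$$0\to\mathcal L(\Lambda^jA)\to\mathcal L(\Lambda^jE)\to\mathcal L(\Lambda^{j-1}E\otimes U)\to\cdots\to\mathcal L(S^jU)\to0.\tag{2}$$

If $E$ is a module for the whole reductive group, then $\mathcal L(E)$ is trivial. Twisting (2) by $\mathcal L(\lambda)$ then gives the following.

> $(*)$ If $\mathcal L(S^tU\otimes\mathbb C_\lambda)$ has no higher cohomology for $0\le t\le j$, then $H^q(\mathcal L(\Lambda^jA\otimes\mathbb C_\lambda))=0$ for $q>j$.

Indeed, the twisted complex is then an acyclic resolution of length $j$.

### Reduction to degree zero

A set $S$ of simple roots defines a grading $\mathfrak g=\bigoplus_k\mathfrak g(k)$, in which the roots of $S$ have degree $1$ and the other simple roots have degree $0$. Let $Q$ be the parabolic subgroup with Lie algebra $\mathfrak g(\ge0)$, and let $M$ be its Levi subgroup. Put
$$B_M=B\cap M,\qquad\mathcal B_M=Q/B=M/B_M.$$
Every ideal $I$ is the direct sum of the $B_M$-modules $I\cap\mathfrak g(k)$.

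Let $r\in\{1,2,3\}$ be the ratio of the squared lengths of long and short roots, with $r=1$ in simply laced types.

**Lemma 4.** *Let $\lambda$ be dominant, with $\langle\lambda,\alpha^\vee\rangle\ge rj-1$ for all $\alpha\in S$. For every ideal $I$, every dominant $\kappa$ and every $i$,*
$$[H^i_j(I,\lambda):V_\kappa^*]=\bigl[H^i(\mathcal B_M,\mathcal L(S^jI\otimes\mathbb C_\lambda)):(V^M_\kappa)^*\bigr].$$

*Proof.* Let $N^i$ be the $Q$-module $H^i(\mathcal B_M,\mathcal L(S^jI\otimes\mathbb C_\lambda))$. The $i$-th direct image of our bundle on $G/Q$ is $G\times^QN^i$. By Bott's theorem for $M$, each composition factor of $N^i$ has the form $(V^M_\nu)^*$, where $\nu$ is $M$-dominant and
$$\nu+\rho=w(\lambda+\rho+\gamma_1+\dots+\gamma_j)$$
for some $w\in W_M$ and positive roots $\gamma_t$.

Let $\alpha\in S$ and $\beta=w^{-1}\alpha$. Then $\beta^\vee$ is a positive coroot in which $\alpha^\vee$ has coefficient $1$, so $\langle\lambda+\rho,\beta^\vee\rangle\ge rj$. Also $\langle\gamma_t,\beta^\vee\rangle\ge-r$, because $\gamma_t\neq-\beta$. Thus $\langle\nu+\rho,\alpha^\vee\rangle\ge0$, and $\nu+\rho$ is dominant for $G$.

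The bundle $G\times^Q(V^M_\nu)^*$ has the same cohomology as $\mathcal L(\nu)$. This is $V_\nu^*$ in degree $0$ if $\nu$ is dominant, and zero otherwise. So the bundles $G\times^QN^i$ have no higher cohomology, and the Leray spectral sequence gives the claim. ∎

### The obstruction

Let $P\supset B$ have Levi subalgebra $\mathfrak l$ with $[\mathfrak l,\mathfrak l]$ simple. Let $\mathfrak a$ be a maximal abelian ideal of the Borel subalgebra $\mathfrak b\cap[\mathfrak l,\mathfrak l]$. Let $S$ consist of the simple roots of $\mathfrak l$ that are not roots of the Levi subalgebra of the normaliser $\mathfrak n_{\mathfrak l}(\mathfrak a)$.

Panyushev's theorem [P3, Theorem 4.2(i)] says that the grading of $\mathfrak l$ defined by $S$ has odd height $2k-1$, and that
$$\mathfrak a=\mathfrak l(\ge k).$$
Grade $\mathfrak g$ by the same set $S$, and put
$$E=\mathfrak g(\ge k),\qquad U=E\cap\mathfrak u_P,\qquad A=E/U.$$
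Then $E$ is an $M$-module, $U$ is a direct summand of the $B_M$-module $\mathfrak u_P$, and the weights of $A$ are exactly the roots of $\mathfrak a$.

**Proposition 5.** *Suppose that $H^q(\mathcal B_M,\mathcal L(\lambda+|\mathfrak a|))\ne0$ for some dominant $\lambda$ and some $q>\dim\mathfrak a$. Then vanishing fails for $\mathfrak u_P$ and the weight $\lambda+N\sum_{\alpha\in S}\omega_\alpha$, for all large $N$.*

*Proof.* Let $d=\dim\mathfrak a$, so that $\Lambda^dA=\mathbb C_{|\mathfrak a|}$. By $(*)$, some $\mathcal L(S^tU\otimes\mathbb C_\lambda)$ with $t\le d$ has higher cohomology on $\mathcal B_M$. It is a direct summand of $\mathcal L(S^t\mathfrak u_P\otimes\mathbb C_\lambda)|_{\mathcal B_M}$.

Adding $N\sum_{\alpha\in S}\omega_\alpha$ to $\lambda$ only twists this cohomology by a character of $M$. For large $N$, its constituents $(V_\kappa^M)^*$ have $\kappa$ dominant for $G$, and Lemma 4 applies. ∎

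## 3. Proof of Theorem 1

Now $\mathfrak l$ has type $A_4$, with simple roots $\alpha_1,\alpha_3,\alpha_4,\alpha_5$. Take the maximal abelian ideal $\mathfrak a$ with roots
$$\alpha_5,\qquad\alpha_4+\alpha_5,\qquad\alpha_3+\alpha_4+\alpha_5,\qquad\alpha_1+\alpha_3+\alpha_4+\alpha_5.$$
Here $S=\{\alpha_5\}$ and $\mathfrak a=\mathfrak l(1)$.

We have $[M,M]=SL_5\times SL_4$, with nodes $\{1,3,4,2\}$ and $\{6,7,8\}$. The $M$-module $\mathfrak g(1)$ is irreducible, with highest weight
$$\gamma=\alpha_1+\alpha_2+2\alpha_3+2\alpha_4+\alpha_5+\alpha_6+\alpha_7+\alpha_8=\omega_3-\omega_5+\omega_8.$$
Thus $\mathfrak g(1)\cong\Lambda^2\mathbb C^5\otimes\mathbb C^4$.

### The key computation

We have
$$|\mathfrak a|=\alpha_1+2\alpha_3+3\alpha_4+4\alpha_5=-3\omega_2+5\omega_5-4\omega_6.$$
For $a,c\ge0$ and $b\ge1$, put
$$\lambda=a\omega_1+b\omega_3+c\omega_5,\qquad\kappa=a\omega_1+(b-1)\omega_3+(c+1)\omega_5.$$
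In the basis $\omega_1,\dots,\omega_8$,
$$\begin{aligned}
\lambda+|\mathfrak a|+\rho={}&(a+1,\,-2,\,b+1,\,1,\,c+6,\,-3,\,1,\,1)\\
\xrightarrow{\,s_2\,}{}&(a+1,\,2,\,b+1,\,-1,\,c+6,\,-3,\,1,\,1)\\
\xrightarrow{\,s_4\,}{}&(a+1,\,1,\,b,\,1,\,c+5,\,-3,\,1,\,1)\\
\xrightarrow{\,s_6\,}{}&(a+1,\,1,\,b,\,1,\,c+2,\,3,\,-2,\,1)\\
\xrightarrow{\,s_7\,}{}&(a+1,\,1,\,b,\,1,\,c+2,\,1,\,2,\,-1)\\
\xrightarrow{\,s_8\,}{}&(a+1,\,1,\,b,\,1,\,c+2,\,1,\,1,\,1).
\end{aligned}$$
So, for $w=s_8s_7s_6s_4s_2\in W_M$,
$$w(\lambda+|\mathfrak a|+\rho)=\kappa+\rho,\qquad\ell(w)=5>4=\dim\mathfrak a.\tag{3}$$

By Bott's theorem and Proposition 5, this already answers Broer's problem in the negative. The next lemma locates the cohomology.

**Lemma 6.** *Let $U_1=\mathfrak u_P\cap\mathfrak g(1)$ and $j\ge4$. As $M$-modules,*
$$H^i(\mathcal B_M,\mathcal L(S^jU_1\otimes\mathbb C_\lambda))^*\cong
\begin{cases}
S^j\mathfrak g(1)\otimes V_\lambda^M,&i=0,\\
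S^{j-4}\mathfrak g(1)\otimes V_\kappa^M,&i=1,\\
0,&i\ge2.
\end{cases}$$

*Proof.* Put $A_1=\mathfrak g(1)/U_1$. Its weights are the four roots of $\mathfrak a$. By (1), our bundle has a resolution with terms
$$S^{j-p}\mathfrak g(1)^*\otimes\mathcal L(\Lambda^pA_1\otimes\mathbb C_\lambda),\qquad0\le p\le4.$$

Each root of $\mathfrak a$ pairs with $\alpha_6^\vee,\alpha_7^\vee,\alpha_8^\vee$ to give $-1,0,0$. If $\sigma$ is a weight of $\Lambda^pA_1$, then $\lambda+\sigma+\rho$ therefore pairs with them to give $1-p,1,1$. For $p=1,2,3$ it is orthogonal to $\alpha_6$, $\alpha_6+\alpha_7$, $\alpha_6+\alpha_7+\alpha_8$, respectively. So these three terms have no cohomology.

The term $p=0$ has cohomology only in degree $0$. By (3), the term $p=4$ has cohomology only in degree $5$, equal to $S^{j-4}\mathfrak g(1)^*\otimes(V^M_\kappa)^*$.

The hypercohomology spectral sequence thus has only two nonzero entries, $E_1^{0,0}$ and $E_1^{-4,5}$. Differentials increase both the first index and the total degree, so none connects these entries. ∎

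### Proof of (a)

The $B_M$-module $S^jU_1$ is a direct summand of $S^j\mathfrak u_P$. By Lemma 6, $H^1(\mathcal B_M,\mathcal L(S^j\mathfrak u_P\otimes\mathbb C_\lambda))$ contains $(V^M_\nu)^*$ for $\nu=\kappa+(j-4)\gamma$.

The $\omega_5$-coefficient of $\nu$ is $c+5-j\ge4$, so $\nu$ is dominant for $G$. Since $r=1$ and $c\ge j-1$, Lemma 4 shows that $V_\nu^*$ occurs in $H^1_j(\mathfrak u_P,\lambda)$. ∎

### Proof of (b)

Take $\lambda=\omega_3$, so that $\kappa=\omega_5$. Lemma 4 does not apply, and we work on $G/B$.

Let $K=\mathfrak g/\mathfrak u_P$. By $(*)$, it suffices to show that $H^5(\mathcal L(\Lambda^4K\otimes\mathbb C_\lambda))\ne0$. Regard $\mathfrak l=\mathfrak p/\mathfrak u_P$ as a $P$-submodule of $K$, and put $R=\Lambda^4K/\Lambda^4\mathfrak l$. There is an exact sequence
$$H^5(\mathcal L(\Lambda^4K\otimes\mathbb C_\lambda))\to H^5(\mathcal L(\Lambda^4\mathfrak l\otimes\mathbb C_\lambda))\to H^6(\mathcal L(R\otimes\mathbb C_\lambda)).$$
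We show that $V^*_{\omega_5}$ occurs in the middle term but not in the last.

*The middle term.* It is $H^5$ of the bundle on $G/P$ with fibre $(\Lambda^4\mathfrak l\otimes V^L_\lambda)^*$. The unipotent radical of $P$ acts trivially on this fibre, so the fibre is completely reducible. The line $\Lambda^4\mathfrak a$ is a highest weight line in $\Lambda^4\mathfrak l$. Hence $\mathcal V_{\lambda+|\mathfrak a|}$ is a direct summand of the bundle. By (3), this summand has $H^5=V^*_{\omega_5}$.

*The last term.* Normalise roots to have squared length $2$. By Bott's theorem, $V^*_{\omega_5}$ can occur only if some weight $\sigma$ of $R$ satisfies
$$\|\lambda+\rho+\sigma\|=\|\omega_5+\rho\|=\bigl\|\lambda+\rho+|\mathfrak a|\bigr\|.$$
We have $(\lambda+\rho,|\mathfrak a|)=12$ and $(|\mathfrak a|,|\mathfrak a|)=20$. So the condition is
$$2(\lambda+\rho,\sigma)+(\sigma,\sigma)=44.\tag{4}$$

Write $\sigma=\gamma_1+\dots+\gamma_4$. Each $\gamma_t$ is zero, a negative root, or a positive root of $\mathfrak l$. The nonzero $\gamma_t$ are distinct, and at least one is negative. Since $(\gamma_s,\gamma_t)\le1$ for $s\ne t$, we have $(\sigma,\sigma)\le20$.

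On the positive roots of $\mathfrak l$, the function $(\lambda+\rho,\cdot)$ takes the values
$$5,4,4,3,3,2,2,1,1,1.$$
On negative roots it is at most $-1$. Therefore $(\lambda+\rho,\sigma)\le5+4+4-1=12$.

If equality holds, both roots of value $4$ occur among the $\gamma_t$. These are $\alpha_1+\alpha_3+\alpha_4$ and $\alpha_3+\alpha_4+\alpha_5$. They are orthogonal, so then $(\sigma,\sigma)\le18$.

In either case the left side of (4) is at most $42$. So (4) has no solution. ∎

### Proof of (c)

Here $I'=U_1\oplus\mathfrak g(\ge2)$, $\lambda=\omega_3+3\omega_5$, $\kappa=4\omega_5$ and $j=4$. By Lemma 4, we may compute the multiplicities of $(V_\kappa^M)^*$ on $\mathcal B_M$.

Decompose $S^4I'$ according to the grading of $\mathfrak g$. The part of degree $t$ contributes only modules $(V^M_\nu)^*$ for which $\nu-\lambda$ has $\alpha_5$-coefficient $t$. By (3), $\kappa-\lambda$ has $\alpha_5$-coefficient $4$. So only the degree $4$ part, which is $S^4U_1$, contributes.

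By Lemma 6, the multiplicity is $1$ in $H^1$ and $0$ in higher degrees. It remains to show that the one-dimensional module $V_\kappa^M$ does not occur in $S^4\mathfrak g(1)\otimes V^M_\lambda$.

The module $V_\lambda^M$ is trivial for $SL_4$ and irreducible of dimension $10$ for $SL_5$. By Cauchy's formula and the standard decomposition of $\Lambda^\bullet(\Lambda^2)$ [We, §2.3],
$$\bigl(S^4(\Lambda^2\mathbb C^5\otimes\mathbb C^4)\bigr)^{SL_4}\cong\Lambda^4(\Lambda^2\mathbb C^5)\cong\mathbb S_{(4,1,1,1,1)}\mathbb C^5\oplus\mathbb S_{(3,2,2,1)}\mathbb C^5.$$
The two summands have dimensions $35$ and $175$, so neither is dual to $V^M_\lambda$. The multiplicity in $H^0$ is therefore $0$, and the coefficient of $q^4$ is $-1$. ∎

## 4. Proof of Theorem 2

Write $\mathbb C^{42}=V_1\oplus\dots\oplus V_7$, where the $V_i\cong\mathbb C^6$ are consecutive coordinate blocks. Grade $\mathfrak g=\mathfrak{gl}_{42}$ by
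$$\mathfrak g(k)=\bigoplus_i\operatorname{Hom}(V_{i+k},V_i).$$
Then $\mathcal B_M=\prod_iFl(V_i)$. Also $I=U_1\oplus\mathfrak g(\ge2)$, where $U_1\subset\mathfrak g(1)$ consists of the $6$-tuples of upper triangular matrices.

Let $D\subset Fl(\mathbb C^6)$ be the inverse image of the Schubert divisor of $Gr(2,6)$. The product $D^7\subset\mathcal B_M\subset G/B$ is a Schubert variety. We take it as $X_w$.

Let $Y$ be the total space of $G\times^BI$ over $X_w$. A point of $Y$ consists of flags $F^1,\dots,F^7\in D$, an element of $\mathfrak g(\ge2)$, and linear maps $x_i:V_{i+1}\to V_i$ for $1\le i\le6$, such that
$$x_i(F^{i+1}_t)\subset F^i_t\quad\text{for all }i,t.$$

The projection $f:Y\to Z:=\mathfrak g(\ge1)$ is proper and commutes with scaling. Hence
$$H^i(Y,\mathcal O_Y)=\bigoplus_jH^i(X_w,\mathcal L(S^jI))$$
is a finitely generated graded $\mathbb C[Z]$-module. By generic flatness and base change, its rank is $h^i(Y_z,\mathcal O)$ for a general scheme-theoretic fibre $Y_z$.

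For general $z$, all the $x_i$ are isomorphisms, so $F^1$ determines the other flags. Thus
$$Y_z\cong D\cap x_1D\cap x_1x_2D\cap\dots\cap x_1\cdots x_6D.$$
This is a bundle, with fibre $Fl(\mathbb C^2)\times Fl(\mathbb C^4)$, over the intersection $C$ of seven general translates of the Schubert divisor of $Gr(2,6)$. In particular $H^i(Y_z,\mathcal O)=H^i(C,\mathcal O)$.

The Grassmannian has dimension $8$, degree $14$ and canonical bundle $\mathcal O(-6)$. By Kleiman's transversality theorem, $C$ is a curve and a complete intersection of seven hyperplane sections. So $\omega_C=\mathcal O_C(1)$ has degree $14$, and $\chi(\mathcal O_C)=-7$.

It follows that $H^1(Y,\mathcal O_Y)$ has positive rank, and that
$$\chi(X_w,\mathcal L(S^jI))=-7\,\frac{j^{\,n-1}}{(n-1)!}+O(j^{\,n-2}),\qquad n=\dim Z.$$
This proves the two displayed assertions of the theorem. They are unchanged by a twist by $\mathcal L(\mu)$ with $\mu=(N,\dots,N)$, since that line bundle is trivial.

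Finally, let $\Psi$ be the set of roots of $I$. In [BMP], the nonsymmetric Catalan function is defined by
$$H(\Psi;\mu;w)=\pi_w\,\operatorname{poly}\Bigl(\mathbf x^\mu\prod_{(r,s)\in\Psi}(1-qx_r/x_s)^{-1}\Bigr).$$
Here $\pi_w$ is the Demazure operator, and the truncation $\operatorname{poly}$ fixes every polynomial.

For $N\ge j$, the coefficient of $q^j$ inside the brackets is a polynomial. By the Demazure character formula, the coefficient of $q^j$ in $H(\Psi;\mu;w)$, evaluated at $\mathbf x=(1,\dots,1)$, then equals $\chi(X_w,\mathcal L(S^jI))$. This is negative for large $j$, so some monomial coefficient is negative. ∎

## 5. Proof of Theorem 3

We may replace $G$ by the adjoint group. Let $X=G\times^BI$. The image of the proper map $\pi:X\to\mathfrak g$ is the closure of a nilpotent orbit $O$. Let
$$X\xrightarrow{\,f\,}Y\longrightarrow\overline O$$
be the Stein factorisation. Since $Y$ is affine, it suffices to prove that $Rf_*\mathcal O_X=\mathcal O_Y$.

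**Step 1: $Y$ has rational singularities.** The normalisation of $\overline O$ is Gorenstein with rational singularities [Hi, P1], so it is canonical [KM, Corollary 5.24].

The normal variety $Y$ is finite over it. By equivariance, this finite map is étale over $O$, whose complement has codimension at least $2$. So $Y$ is log terminal [KM, Proposition 5.20], and hence has rational singularities [KM, Theorem 5.22].

**Step 2: for $e\in O$, the fibre $F=\pi^{-1}(e)$ has $H^p(F,\mathcal O_F)=0$ for $p>0$.** By generic smoothness and equivariance, $F$ is smooth and projective. It may be disconnected. Consider the smooth projective family
$$Z=\pi^{-1}(O)\times_O\pi^{-1}(O)=G\times^{G^e}(F\times F)\longrightarrow O.$$

The smooth variety $Z$ is open in
$$X\times_{\mathfrak g}X=\{(gB,g'B,x):x\in gI\cap g'I\}.$$
The latter is a finite union of vector bundles over the $G$-orbits in $G/B\times G/B$, and these orbits are rational varieties. So every connected component of $Z$ is rational. A smooth projective compactification $\overline Z$ therefore has $H^{2p,0}(\overline Z)=0$ for $p>0$.

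The monodromy of the family acts through the diagonal action of $\Gamma=G^e/(G^e)^\circ$. Deligne's global invariant cycle theorem [De, Théorème 4.1.1] says that the restriction
$$H^{2p}(\overline Z,\mathbb Q)\to H^{2p}(F\times F,\mathbb Q)^\Gamma$$
is surjective. It is a morphism of Hodge structures, so
$$\bigl(H^{p,0}(F)\otimes H^{p,0}(F)\bigr)^\Gamma=0.$$

For an adjoint simple group, $\Gamma$ is an elementary abelian $2$-group or one of $S_3,S_4,S_5$ [CM]. All representations of these groups are self-dual, so the tensor square of a nonzero representation has nonzero invariants. Hence $H^{p,0}(F)=0$. By Hodge symmetry, $H^p(F,\mathcal O_F)=0$.

**Step 3: conclusion.** We use the following case of Kollár's theorem [Ko, Theorem 7.1]. Let $h$ be a surjective morphism of smooth projective varieties, whose general fibre is connected and has $H^{p}(\mathcal O)=0$ for $p>0$. Then $Rh_*\mathcal O=\mathcal O$. By compactifying, the same holds for projective morphisms of smooth quasi-projective varieties.

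Choose projective birational morphisms $u:Y'\to Y$ and $v:X'\to X$, with $X'$ and $Y'$ smooth, such that $f$ lifts to $h:X'\to Y'$. A general fibre of $h$ is smooth, connected and birational to a component of $F$. By Step 2 and the birational invariance of $h^p(\mathcal O)$, Kollár's theorem applies to $h$.

Using the smoothness of $X$ for the first equality and Step 1 for the last, we obtain
$$Rf_*\mathcal O_X=Rf_*Rv_*\mathcal O_{X'}=Ru_*Rh_*\mathcal O_{X'}=Ru_*\mathcal O_{Y'}=\mathcal O_Y.\qquad∎$$

In particular, $m^0_{\kappa,I}(q)$ has nonnegative coefficients for every ideal in every type.
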